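\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sf}{\mathbb{S}^2}
\newcommand{\K}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title{\textbf{Gauss maps of complete surfaces with constant mean curvature
and a conjecture of do Carmo}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnote{\textbf{Mathematics subject classification 2020}:
primary 53A10, 53C43; secondary 35B50.\par
\textbf{ \ Keywords}: constant mean curvature, Gauss map, harmonic maps,
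maximum principles.}
Let $M$ be a complete surface immersed in $\R^3$ with non-zero constant mean
curvature. A conjecture of do Carmo asserts that, unless $M$ is a round
cylinder, its Gauss image contains a neighbourhood of a great circle. We show
that this is false, even for properly immersed periodic annuli. We also prove
two substitutes for the conjecture. By means of the weak maximum principle, we
show that the complement of the closure of the Gauss image always has convex
components. We then use this to prove that the closure contains a great circle
whenever $M$ has subexponential area growth.
\end{abstract}

\section{Introduction}

In 1982 Hoffman, Osserman and Schoen, \cite{HOS}, proved that a complete
surface of constant mean curvature in $\R^3$ whose Gauss image lies in a closed
hemisphere is a plane or a right circular cylinder. Their theorem has been
carried over to Lie groups, homogeneous spaces and symmetric spaces,
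\cite{EFFR}, \cite{BR}, \cite{RR}. In $\R^3$ itself, however, little is known
about what the Gauss image must contain. Delaunay's unduloids show that it can
be an arbitrarily thin band around a great circle, and a conjecture attributed
to do Carmo (see \cite{BR}, \cite{RR}) predicts that nothing worse can happen:
\begin{quote}
The Gauss image of a complete surface of constant mean curvature in $\R^3$,
other than a plane or a right circular cylinder, contains a neighbourhood of
some great circle.
\end{quote}
For minimal surfaces this follows from Fujimoto's theorem, \cite{F}. The
question is also asked in a weaker form, which only requires the image to
contain a great circle, and in that form it was studied for helicoidal surfaces
by Seaman, \cite{Se}. To our knowledge, neither form has been decided. In this
paper we disprove the conjecture, and we prove the weaker form, for the closure
of the image, on a large class of surfaces.\par

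By a theorem of Ruh and Vilms, \cite{RV}, the Gauss map of a surface with
constant mean curvature $H\neq 0$ is harmonic. Its energy density is bounded
away from zero. Maps with these two properties and values in Euclidean space
cannot stay in a non-degenerate cone when the domain is stochastically complete.
This is Atsuji's extension, \cite{At}, of a result of Omori, \cite{O}, and it
was made quantitative by Mari and Rigoli, \cite{MR}. Their tool is the following
property of the operator $L=|df|^{-2}\Delta$ attached to a map $f$ with
$|df|>0$.
\begin{quote}
The \emph{weak maximum principle} holds for $L$ on $M$ if every $u\in C^2(M)$
with $u^*=\sup_M u<+\infty$ admits points $x_k$ such that
$$
u(x_k)\rightarrow u^*, \qquad \limsup_{k\rightarrow +\infty} Lu(x_k)\le 0 .
$$
\end{quote}
It is equivalent to the $L$-stochastic completeness of $M$, see \cite{PRS}. By
the Omori--Yau principle, \cite{O}, \cite{Y}, it holds when $M$ is complete,
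its Ricci curvature is bounded below and $\inf_M|df|>0$. (For a recent use of
that principle on minimal surfaces, see \cite{AM}.)\par
The idea we borrow from \cite{MR} is to adjust a barrier until one of its
superlevel sets is trapped in a region of the target where $Lu$ has a positive
lower bound, and to apply the weak maximum principle on that set only. On the
unit sphere the barrier of \cite{MR} becomes an affine function, and the part of
the cone is played by a geodesic triangle.\\
\par
We fix some notation. If $a,b\in\Sf$ are not antipodal, $[a,b]$ is the shortest
arc joining them. An open set $V\subset\Sf$ is \emph{convex} if it contains no
antipodal pair and $[a,b]\subset V$ for all $a,b\in V$. Throughout,
$\varphi:M\rightarrow\R^3$ is an immersion of a connected surface with constant
mean curvature $H\neq0$, scaled so that $H=1/2$. We write $N$ for its Gauss map,
$A$ for its shape operator, $A^\circ$ for the traceless part of $A$ and $K$ for
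its Gaussian curvature. Thus
\begin{equation}\label{basic}
\Delta N=-|dN|^2N, \qquad |dN|^2=|A|^2\ge \frac12, \qquad K\ge-\frac12|A|^2 .
\end{equation}

\begin{Definition}
Given a map $f:M\rightarrow\Sf$, we set $\K_f=\overline{f(M)}$. The connected
components of $\Sf\setminus\K_f$ are called the \emph{gaps} of $f$.
\end{Definition}

\begin{Theorem}\label{convex}
Let $M$ be a Riemannian manifold and let $f:M\rightarrow\Sf$ be a harmonic map
with $|df|>0$. Assume that the weak maximum principle holds for
$L=|df|^{-2}\Delta$. Then every gap of $f$ is convex. If there are at most two
gaps, then $\K_f$ contains a great circle.
\end{Theorem}

For Gauss maps no assumption beyond completeness is needed.

\begin{Corollary}\label{gauss}
Let $\varphi:M\rightarrow\R^3$ be a complete surface with non-zero constant mean
curvature. Then every gap of $N$ is convex. In particular, $\K_N$ meets every
connected subset of $\Sf$ which is not contained in an open hemisphere. If $N$
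has at most two gaps, then $\K_N$ contains a great circle.
\end{Corollary}

\begin{Remark}
Restrictions on the image of a harmonic map into a sphere are usually obtained
from convex functions on the target. See in particular Jost, Xin and Yang,
\cite{JXY}, who construct such functions on compact subsets of the complement of
a half great circle. When $M$ is compact, Theorem \ref{convex} is a consequence
of the classical maximum principle in the same spirit. The point of Corollary
\ref{gauss} is that it assumes nothing on the curvature, the growth or the
conformal type of $M$.
\end{Remark}

Corollary \ref{gauss} also indicates how the conjecture might fail. Two convex
gaps are always separated by a great circle, but a whole band fits between them
only if their closures are disjoint. Our first main result is that they can
touch.

\begin{Theorem}\label{counter}
For every $\varepsilon>0$ there exists a complete, properly immersed annulus
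$\mathbb{S}^1\times\R\rightarrow\R^3$ with $H=1/2$, invariant under a
translation and not flat, with the following properties:
\begin{itemize}
\item[$i)$] its Gauss image is compact, contains the equator $\{z_3=0\}$ and is
contained in the band $\{|z_3|<\varepsilon\}$;
\item[$ii)$] its Gauss image meets the closed meridian
$\mathcal{M}=\{z\in\Sf: z_1\ge0,\ z_2=0\}$ at the single point $(1,0,0)$.
\end{itemize}
Consequently the Gauss image contains no neighbourhood of any great circle, and
do Carmo's conjecture is false.
\end{Theorem}

\begin{Remark}
The examples bifurcate from the doubly covered round cylinder. They are built
from the separable solutions of the sinh-Gordon equation with which Abresch,
\cite{Ab}, and Walter, \cite{W}, described Wente's tori, so we claim no novelty
for the family itself. What we observe is that the Gauss map is constant along
certain curves, and that one closing condition sends all these curves to the same
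point.
\end{Remark}

We turn to the weaker form of the question. Convexity alone does not suffice,
since a finite union of disjoint spherical caps can meet every great circle. Our
second main result excludes this for maps defined on the plane, and it may be
regarded as a spherical counterpart of the cone theorem recalled above.

\begin{Theorem}\label{plane}
Let $f:\R^2\rightarrow\Sf$ be a harmonic map with
$0<\inf|df|\le\sup|df|<+\infty$. Then $\K_f$ contains a great circle.
\end{Theorem}

Denoting by $B_r$ the geodesic ball of radius $r$ about a fixed point of $M$, we
deduce

\begin{Corollary}\label{circle}
Let $\varphi:M\rightarrow\R^3$ be a complete surface with non-zero constant mean
curvature. Assume either that
\begin{equation}\label{growth}
\lim_{r\rightarrow+\infty}\frac{\log\mathrm{Area}(B_r)}{r}=0,
\end{equation}
or that $M$ contains geodesic balls of arbitrarily large radius without
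umbilics. Then the closure of the Gauss image contains a great circle.
\end{Corollary}

\begin{Remark}[\textbf{Sharpness of Corollary \ref{circle}}]
The annuli of Theorem \ref{counter} have linear area growth and no umbilics.
Hence the great circle in Corollary \ref{circle} cannot be replaced by a
neighbourhood of one, even when cylinders are excluded. On the other hand, we
have not been able to dispense with the assumptions of the corollary, nor with the
closure. The weaker form of the question therefore remains open in full
generality; see the last section.
\end{Remark}

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{convex}}
We write $\K=\K_f$ and begin with the following claim.
\begin{quote}
\emph{Let $T$ be a closed geodesic triangle contained in an open hemisphere. If
two of its closed sides are disjoint from $\K$, then so is $\mathrm{Int}(T)$.}
\end{quote}
Choose $v\in\R^3$ with $\langle z,v\rangle\ge1$ on $T$. Choose $w\in\R^3$ such
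that $\langle z,w\rangle$ vanishes on the third side and is positive on
$\mathrm{Int}(T)$. Suppose that $\K$ meets $\mathrm{Int}(T)$. Then the continuous
function
$$
\mu(s)=\min_{z\in\K\cap T}\langle z,v-sw\rangle
$$
satisfies $\mu(0)\ge1$ and $\mu(s)\rightarrow-\infty$ as $s\rightarrow+\infty$.
Fix $s$ with $\mu(s)=1/2$, and set
$$
u=\langle f,sw-v\rangle, \qquad \Omega=f^{-1}(\mathrm{Int}(T)).
$$
The set $\K\cap\partial T$ lies in the third side, where
$\langle z,v-sw\rangle\ge1$. Hence $u\le-1$ on $\partial\Omega$. For the same
reason the minimum defining $\mu(s)$ is attained in $\mathrm{Int}(T)$, so
$\sup_\Omega u=-1/2$. Since $\Delta f=-|df|^2f$, we have
\begin{equation}\label{Lu}
Lu=-u\ge\frac12 \qquad \text{on } \Omega .
\end{equation}
Let $\chi$ be a smooth non-decreasing function equal to $-3/4$ on
$(-\infty,-7/8]$ and to the identity on $[-5/8,+\infty)$. Define
$\widetilde u=\chi(u)$ on $\Omega$ and $\widetilde u=-3/4$ elsewhere. Then
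$\widetilde u$ is smooth and $\sup_M\widetilde u=-1/2$. By \eqref{Lu},
$L\widetilde u\ge1/2$ wherever $\widetilde u>-5/8$. This contradicts the weak
maximum principle and proves the claim.\par

Now let $V$ be a gap, and let $a,b,c$ be points of an open hemisphere. We assert
that
\begin{equation}\label{two}
[a,c]\cup[c,b]\subset V \quad\Longrightarrow\quad [a,b]\subset V .
\end{equation}
This is clear if the three points lie on a great circle. Otherwise, use central
projection to dilate the triangle $abc$ slightly about one of its interior
points. Two sides of the larger triangle still lie in $V$. By the claim its
interior misses $\K$. This interior is connected and contains $[a,b]$, whence
\eqref{two}.\par

Fix $a\in V$ and let $V_a$ be the set of $z\in V\setminus\{-a\}$ such that
$[a,z]\subset V$. It is open and contains $a$. It is also closed in
$V\setminus\{-a\}$. Indeed, if $z_k\in V_a$ tend to $z\in V\setminus\{-a\}$, then
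for large $k$ the points $a,z_k,z$ lie in an open hemisphere and
$[z_k,z]\subset V$, so \eqref{two} applies. As $V\setminus\{-a\}$ is connected,
$V_a=V\setminus\{-a\}$. If $-a$ belonged to $V$, then every arc from $a$ to a
point near $-a$ would lie in $V$, and we would get $V=\Sf$. This is absurd, so
$V$ is convex.\par

The cone over a gap is thus an open convex subset of $\R^3\setminus\{0\}$. One
such cone lies in an open half-space, and two disjoint ones are separated by a
plane through the origin which meets neither of them. If there are at most two
gaps, we obtain in this way a great circle contained in $\K$. $\blacktriangle$

\subsection{Proof of Corollary \ref{gauss}}
We need a curvature bound. It comes from a familiar rescaling argument, compare
\cite{Ro}.

\begin{Lemma}\label{bound}
If $M$ is complete and $\K_N\neq\Sf$, then $\sup_M|A|<+\infty$.
\end{Lemma}
\noindent\textbf{Proof:}
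Suppose not. By completeness we can pick points $x_k$ such that
$\lambda_k=|A|(x_k)\rightarrow+\infty$ and $|A|\le2\lambda_k$ on the geodesic
ball of radius $k/\lambda_k$ about $x_k$. The immersions
$\lambda_k(\varphi-\varphi(x_k))$, based at $x_k$, have mean curvature tending to
zero and bounded second fundamental form on larger and larger balls. A
subsequence converges smoothly to a complete minimal surface with $|A|=1$ at its
base point. The Gauss image of this surface lies in $\K_N$. But the Gauss image
of a complete non-flat minimal surface is dense, by Osserman's theorem,
\cite{Os}. This is a contradiction. $\blacktriangle$\\

If $N$ has no gaps there is nothing to prove. Otherwise, Lemma \ref{bound} and
\eqref{basic} show that $K$ is bounded below and that $|dN|^2\ge1/2$. Hence the
weak maximum principle holds for $|dN|^{-2}\Delta$, and Theorem \ref{convex}
applies. Finally, a connected set which misses $\K_N$ lies in a gap, and
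therefore in an open hemisphere. $\blacktriangle$

\subsection{Proof of Theorem \ref{counter}}
\textbf{Step 1: a solution of the sinh-Gordon equation.}
Let $(\delta,\beta)$ be close to $(0,1/4)$. Let $F(x)$ and $G(y)$ be the
solutions of
$$
F''=-\beta F-2\delta^2F^3, \qquad G''=-(1-\beta)G-2\delta^2G^3
$$
such that $F(0)=0$, $F'(0)=1$, $G(0)>0$, $G'(0)=0$ and
$$
(F')^2=1-\beta F^2-\delta^2F^4, \qquad (G')^2=1-(1-\beta)G^2-\delta^2G^4 .
$$
Both are periodic. If $a$ and $b$ denote their half-periods, then
$$
F(x+a)=-F(x), \qquad G(y+b)=-G(y).
$$
All these objects depend smoothly on $(\delta,\beta)$, and $a=\pi/\sqrt\beta$
when $\delta=0$.\par
Put $p=\delta F(x)G(y)$ and $q=\delta^2(F^2+G^2)$. For small $\delta$ we have
$|p|<1$, and a direct computation gives
$$
\Delta p=-p(1+2q), \qquad |\nabla p|^2=q(1-p^2)-p^2 .
$$
Hence $\omega=2\,\mathrm{artanh}\,p$ satisfies
\begin{equation}\label{sinh}
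\Delta\omega+\sinh\omega\cosh\omega
=\frac{2\big[(1-p^2)\Delta p+2p|\nabla p|^2+p(1+p^2)\big]}{(1-p^2)^2}=0 .
\end{equation}

\noindent\textbf{Step 2: the surface.}
Equation \eqref{sinh} is the integrability condition of the system
\begin{equation}\label{frame}
\begin{array}{ll}
(E_1)_x=-\omega_yE_2+\cosh\omega\,N, \qquad & (E_1)_y=\omega_xE_2,\\[0.1cm]
(E_2)_x=\omega_yE_1, & (E_2)_y=-\omega_xE_1+\sinh\omega\,N,\\[0.1cm]
N_x=-\cosh\omega\,E_1, & N_y=-\sinh\omega\,E_2 .
\end{array}
\end{equation}
We solve it on $\R^2$, prescribing at the origin the orthonormal frame
$$
E_1=(0,-1,0), \qquad E_2=(0,0,-1), \qquad N=P:=(1,0,0).
$$
By \eqref{frame} the form $e^\omega(E_1dx+E_2dy)$ is closed. Its primitive
$\varphi:\R^2\rightarrow\R^3$ is an immersion with metric
$e^{2\omega}(dx^2+dy^2)$, Gauss map $N$ and principal curvatures
$e^{-\omega}\cosh\omega$ and $e^{-\omega}\sinh\omega$. So $H=1/2$. The metric is
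complete because $\omega$ is bounded, and it is not flat if $\delta\neq0$.\\

\noindent\textbf{Step 3: the closing condition.}
On the line $y=0$ we have $\omega_y=0$. There, \eqref{frame} shows that $E_2$ is
constant and that
\begin{equation}\label{equator}
N=(\cos\vartheta,\sin\vartheta,0), \qquad E_1=(\sin\vartheta,-\cos\vartheta,0),
\end{equation}
where $\vartheta(x)=\int_0^x\cosh\omega(s,0)\,ds$. The number $\vartheta(a)$ is a
smooth function of $(\delta,\beta)$ which equals $\pi/\sqrt\beta$ for $\delta=0$.
By the implicit function theorem there is a smooth function
$\beta=\beta(\delta)$, with $\beta(0)=1/4$, for which $\vartheta(a)=2\pi$. We
make this choice from now on. Since $\omega(x+a,y)=-\omega(x,y)$, we get
\begin{equation}\label{closing}
\vartheta(x+a)=\vartheta(x)+2\pi .
\end{equation}
In particular the frame at the points $(ja,0)$, $j\in\Z$, coincides with the
frame at the origin. On each line $x=ja$ the function $\omega$ vanishes, so
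$N_y=0$ there. Therefore
\begin{equation}\label{pinch}
N(ja,y)=P \qquad \text{for all } j\in\Z,\ y\in\R .
\end{equation}

\noindent\textbf{Step 4: periodicity.}
Along $x=0$ we have $\omega_x=2\delta G(y)$, so the pair $(E_1,E_2)$ rotates
about $P$ through the angle $2\delta\int_0^yG$. This angle vanishes for $y=2b$.
Thus the frame takes the same value at $(0,0)$, $(2a,0)$ and $(0,2b)$. The
coefficients of \eqref{frame} have periods $(2a,0)$ and $(0,2b)$. By uniqueness,
so does the frame, and hence so does $d\varphi$. Next, along $y=0$,
$$
\varphi(2a,0)-\varphi(0,0)=\int_0^{2a}\cosh\omega\,E_1\,dx
+\int_0^{2a}\sinh\omega\,E_1\,dx .
$$
The first integral equals $N(0,0)-N(2a,0)=0$. The second vanishes because
$x\mapsto x+a$ changes the sign of $\sinh\omega$ and, by \eqref{equator} and
\eqref{closing}, preserves $E_1$. Hence $\varphi$ descends to the annulus
$(\R/2a\Z)\times\R$.\par
Moreover $\varphi(x,y+2b)=\varphi(x,y)+\tau$ for a constant vector $\tau$. For
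$\delta=0$ this vector is $2b\,(0,0,-1)$, so $\tau\neq0$ for small $\delta$, and
the immersion of the annulus is proper. The Gauss image is compact, since $N$ is
doubly periodic, and it contains the equator by \eqref{equator}.\\

\noindent\textbf{Step 5: the Gauss image.}
As $\delta\rightarrow0$, the map $N$ converges to $(\cos x,\sin x,0)$ in $C^1$ on
compact sets, while its periods remain bounded. So, for small $\delta$, we have
$|N_3|<\min\{\varepsilon,1/2\}$ on the whole plane, which completes the proof of
$i)$. Let $\theta:\R^2\rightarrow\R$ be the continuous longitude of $N$ with
$\theta(0,0)=0$. For the same reason, $\theta_x>0$ on the whole plane when
$\delta$ is small. By \eqref{equator}, \eqref{closing} and \eqref{pinch},
$$
\theta(ja,y)=2\pi j \qquad \text{for all } j\in\Z,\ y\in\R .
$$
Since $\theta$ is strictly increasing in $x$, it takes values in $2\pi\Z$ only on
the lines $x=ja$, and there $N=P$. This proves $ii)$.\par

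Every great circle meets $\mathcal{M}$, because $\mathcal{M}$ is connected and
contains two antipodal points. A neighbourhood of a great circle therefore
contains infinitely many points of $\mathcal{M}$, and by $ii)$ it cannot lie in
the Gauss image. $\blacktriangle$

\subsection{Proof of Theorem \ref{plane}}
We attach a vector to each gap by averaging, in the manner of Schwartzman's
asymptotic cycles, \cite{Sc}. The vectors are modelled on the vertices of
Maxwell's reciprocal diagram of a network in equilibrium. They behave like
corners of a convex body, and yet they all lie on one line.\\

\noindent\textbf{Step 1: reduction to a recurrent map.}
By elliptic estimates all the derivatives of $f$ are bounded. Thus the closure
of the set of its translates is compact in $C^\infty_{\mathrm{loc}}$. By Zorn's
lemma it contains a minimal non-empty closed translation-invariant subset. Any
element of this subset satisfies the assumptions of the theorem, and its image
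lies in $\K_f$. So we may assume that $f$ itself belongs to it.\par

Let $\mathcal{J}$ be the compact closure of the set of values of $(f,df)$. We
shall use the following form of Birkhoff's recurrence theorem. If $\Xi\ge0$ is
a continuous function on $\mathcal{J}$ and $\Xi(f,df)\not\equiv0$, then there
exist $R,c>0$ such that
\begin{equation}\label{recurrent}
\int_{B_R(x)}\Xi(f,df)\ge c \qquad \text{for every } x\in\R^2 .
\end{equation}
Indeed, otherwise some limit $g$ of translates of $f$ would satisfy
$\Xi(g,dg)\equiv0$. By minimality $f$ is in turn a limit of translates of $g$, a
contradiction.\par

Since $\R^2$ is flat and $\inf|df|>0$, Theorem \ref{convex} applies to $f$. Its
gaps are convex, and it is enough to show that there are at most two of them.
Suppose, on the contrary, that $V_0,V_1,V_2$ are distinct gaps.\\

\noindent\textbf{Step 2: a mean value.}
For $i\neq j$, we call \emph{$(i,j)$-form} a smooth closed $1$-form $\alpha$ on
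$\Sf\setminus(D_i\cup D_j)$, where $D_i\subset V_i$ and $D_j\subset V_j$ are some
compact convex sets, whose period along a loop going once counterclockwise around
$D_i$ is $1$. Because the gaps are convex, the sets $D_i,D_j$ can be enlarged to
contain any given compact subsets of $V_i,V_j$. Hence any two $(i,j)$-forms
differ by an exact form in a neighbourhood of $\K_f$.\par

Fix a $(1,0)$-form $\alpha_1$ and a $(2,0)$-form $\alpha_2$. The forms
$f^*\alpha_i$ are closed and bounded on $\R^2$. Since $f\times\Delta f=0$, the
same holds for the $\R^3$-valued form $f\times *df$. We can therefore write
$$
f^*\alpha_1=dh_1, \qquad f^*\alpha_2=dh_2, \qquad f\times *df=dY,
$$
for a Lipschitz map $h=(h_1,h_2,Y):\R^2\rightarrow\R^5$. Along a sequence
$R\rightarrow+\infty$, the maps $h(R\,\cdot)/R$ converge locally uniformly to a
Lipschitz map, and by Rademacher's theorem this limit is differentiable at some
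point. A diagonal argument then gives $x_k\in\R^2$ and $R_k\rightarrow+\infty$
such that
$$
h^k(x)=\frac{h(x_k+R_kx)-h(x_k)}{R_k}
$$
converges uniformly on the closed unit disc to a \emph{linear} map
$h^\infty=(h_1^\infty,h_2^\infty,Y^\infty)$. After passing to a further
subsequence, the limit
$$
\m(\Theta)=\lim_{k\rightarrow+\infty}\frac{1}{\pi R_k^2}\int_{B_{R_k}(x_k)}\Theta
$$
exists for every $2$-form $\Theta$ on $\R^2$ whose coefficient is $\Xi(f,df)$
with $\Xi\in C^0(\mathcal{J})$. The mean $\m$ has three properties.
\begin{itemize}
\item[$(a)$] If $\Theta$ has a bounded primitive, then $\m(\Theta)=0$. This is
Stokes' theorem.
\item[$(b)$] If $\Xi\ge0$ and $\Theta\not\equiv0$, then $\m(\Theta)>0$. This
follows from \eqref{recurrent}.
\item[$(c)$] If $g_1,g_2$ are two components of $h$, then
$\m(dg_1\wedge dg_2)$ is the coefficient of the constant form
$dg_1^\infty\wedge dg_2^\infty$. Indeed, the mean is the limit of
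$\pi^{-1}\int_{\partial B_1}g_1^k\,dg_2^k$, and the functions $g_i^k$ are
uniformly Lipschitz and converge uniformly.
\end{itemize}

\noindent\textbf{Step 3: three collinear vectors.}
Let $\alpha$ be an $(i,j)$-form and set
$$
Z_{ij}=\m(f^*\alpha\wedge dY)\in\R^3 .
$$
For a function $\phi$ defined near $\K_f$, the form $f^*d\phi\wedge dY$ has the
bounded primitive $\phi(f)\,dY$. So, by $(a)$, $Z_{ij}$ does not depend on the
choice of $\alpha$. Put $Z_0=0$, $Z_1=Z_{10}$ and $Z_2=Z_{20}$. Comparing periods
on the complement of three compact convex sets, one in each $V_i$, we find
\begin{equation}\label{difference}
Z_{ij}=Z_i-Z_j .
\end{equation}
That complement is a connected non-compact surface, so the $2$-form
$\alpha_1\wedge\alpha_2$ is exact on it. Hence $dh_1\wedge dh_2$ has a bounded
primitive, and $(a)$, $(c)$ give $dh_1^\infty\wedge dh_2^\infty=0$. The constant
covectors $dh_1^\infty$ and $dh_2^\infty$ are thus linearly dependent. By $(c)$
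again, $Z_i$ is the coefficient of $dh_i^\infty\wedge dY^\infty$ for $i=1,2$. We
conclude that
\begin{equation}\label{collinear}
Z_0,\ Z_1,\ Z_2 \quad \text{lie on a line.}
\end{equation}

\noindent\textbf{Step 4: a sign.}
We claim that, for $i\neq j$,
\begin{equation}\label{sign}
\langle Z_{ij},Q\rangle\ge0 \quad \text{for every } Q\in V_i,
\qquad \text{and} \qquad Z_{ij}\neq0 .
\end{equation}
Take $Q\in V_i$ and $Q'\in V_j\setminus\{-Q\}$. Let $(\rho,\theta)$ be geodesic
polar coordinates about $Q$, with $\theta$ increasing counterclockwise, in which
$Q'=(\rho_0,0)$. Choose $\eta>0$ so small that the arc
$\Gamma=\{\rho=\rho_0,\ |\theta|\le\eta\}$ lies in $V_j$. Let $\chi\ge0$ be a
smooth function supported in $(-\eta,\eta)$ with $\chi(0)>0$ and $\int\chi=1$.
Define
$$
\alpha=\chi(\theta)\,d\theta \quad \text{for } \rho<\rho_0, \qquad
\alpha=0 \quad \text{for } \rho\ge\rho_0 .
$$
This form is smooth and closed outside $\{Q\}\cup\Gamma$, so it is an
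$(i,j)$-form. On the sphere we have
$\langle z\times dz,Q\rangle=\sin^2\rho\,d\theta$. Regarding $\rho$ and $\theta$
as functions on $\R^2$ through $f$, we obtain
\begin{equation}\label{positive}
f^*\alpha\wedge\langle dY,Q\rangle=\chi(\theta)\sin^2\rho\;d\theta\wedge *d\theta
\end{equation}
where $\rho<\rho_0$, while the left-hand side vanishes elsewhere. This $2$-form
is non-negative, which proves the first assertion in \eqref{sign}.\par

For the second, let $U$ be the union of the open arcs joining a point of $V_i$ to
a non-antipodal point of $V_j$. The set $U$ is open. Each of these arcs meets
$\K_f$, because its endpoints lie in different gaps. Hence $U$ contains a value
$f(x_o)$. Take an arc of this kind through $f(x_o)$, with endpoints $Q\in V_i$
and $Q'\in V_j$. Since $df_{x_o}\neq0$, after rotating the arc slightly about
$f(x_o)$ we may assume that the image of $df_{x_o}$ is not tangent to it. With
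this choice of $Q$ and $Q'$, the form \eqref{positive} is positive at $x_o$. By
$(b)$ we get $\langle Z_{ij},Q\rangle>0$, and \eqref{sign} is proved.\\

\noindent\textbf{Step 5: conclusion.}
By \eqref{difference}, \eqref{collinear} and \eqref{sign}, the points
$Z_0,Z_1,Z_2$ are distinct and collinear. One of them, say $Z_i$, lies between
the other two, $Z_j$ and $Z_l$. Then $Z_{ij}$ and $Z_{il}$ are non-zero and point
in opposite directions. Applying \eqref{sign} to both, we find that
$\langle Z_{ij},Q\rangle=0$ for every $Q$ in the open set $V_i$. This is
impossible, and the proof is complete. $\blacktriangle$

\subsection{Proof of Corollary \ref{circle}}
We may assume that $\K_N\neq\Sf$, so that $|A|$ is bounded by Lemma \ref{bound}.
Then $M$ is locally a graph over a disc of fixed radius, with uniform bounds on
all derivatives. Hence, for any sequence $x_k\in M$, a subsequence of the
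immersions $\varphi-\varphi(x_k)$, based at $x_k$, converges smoothly to a
complete connected surface with $H=1/2$. We call such a surface a \emph{limit}
of $M$.\par
The Gauss image of a limit lies in $\K_N$. In particular, neither $M$ nor any of
its limits is a round sphere. Their Hopf differentials are therefore not
identically zero, and their umbilics are isolated and have negative index. It
follows that every umbilic of a limit is approached by umbilics of $M$. The same
remarks apply to the limits of a limit. Finally, holomorphy of the Hopf
differential gives
\begin{equation}\label{hopf}
\Delta\log|A^\circ|=2K+2\pi\sum_p m_p\,\delta_p
\end{equation}
in the sense of distributions, where $p$ runs over the umbilics and $m_p\ge1$ is
the order of vanishing at $p$.\\

\noindent\textbf{Step 1: condition \eqref{growth} yields arbitrarily large balls
without umbilics.}
In isothermal discs of a fixed size, with uniformly controlled conformal factor,
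the Hopf differential is represented by uniformly bounded holomorphic functions
$\phi$. No sequence of these functions tends to zero, since otherwise some limit
of $M$ would be a sphere. On smaller discs, each $\phi$ is thus the product of a
monic polynomial of bounded degree and a function bounded away from zero and
infinity. So $\phi'/\phi$ is uniformly bounded in $L^1$ on still smaller discs,
and consequently
$$
\sup_{x\in M}\int_{B_1(x)}\big|\nabla\log|A^\circ|\big|<+\infty .
$$
The area form of $\Sf$ is exact in a neighbourhood of $\K_N$, and its pull-back
by $N$ is $K$ times the area form of $M$. Hence $K=\mathrm{div}\,\xi$ for a
bounded vector field $\xi$. By \eqref{hopf}, the field
$X=\nabla\log|A^\circ|-2\xi$ satisfies
\begin{equation}\label{X}
\mathrm{div}X=2\pi\sum_p m_p\,\delta_p, \qquad
\sup_{x\in M}\int_{B_1(x)}|X|<+\infty .
\end{equation}
Let $r$ be the distance from a fixed point and, for $\epsilon\in(0,1)$, set
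$\psi=e^{-\epsilon r}$. By \eqref{growth}, $\psi$ is integrable. The unit balls
of $M$ have area bounded away from zero, and on each of them $\psi$ varies by a
bounded factor. So \eqref{X} and Fubini's theorem give
$\int_M|X|\psi\le C\int_M\psi$, with $C$ independent of $\epsilon$. We test
\eqref{X} against $\psi$ times cut-off functions which increase to $1$ and whose
gradients tend uniformly to zero. In the limit,
\begin{equation}\label{few}
2\pi\sum_p\psi(p)\le\epsilon\int_M|X|\psi\le C\epsilon\int_M\psi .
\end{equation}
Suppose that, for some $R$, every ball of radius $R$ contains an umbilic. Then
the balls $B_R(p)$ cover $M$. Their areas are uniformly bounded, because $K$ is
bounded below. Hence $\int_M\psi\le C'\sum_p\psi(p)$, with $C'$ independent of
$\epsilon$. For small $\epsilon$ this contradicts \eqref{few}.\\

\noindent\textbf{Step 2: passage to the plane.}
Under either assumption we now have points $x_k$ such that $B_k(x_k)$ contains no
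umbilics. The corresponding limit $\Sigma$ has no umbilics. Moreover
$\inf_\Sigma|A^\circ|>0$, for otherwise a limit of $\Sigma$ would have an
umbilic, which would be approached by umbilics of $\Sigma$.\par
Let $g$ be the metric of $\Sigma$. The conformal metric $|A^\circ|\,g$ is
uniformly equivalent to $g$, hence complete, and it is flat by \eqref{hopf}. Its
universal covering is therefore the Euclidean plane. Harmonicity is conformally
invariant in dimension two, so the Gauss map of $\Sigma$ lifts to a harmonic map
$f:\R^2\rightarrow\Sf$. The function $|df|^2=|A|^2/|A^\circ|$ lies between two
positive constants. By Theorem \ref{plane}, $\K_f$ contains a great circle, and
$\K_f\subset\K_N$. $\blacktriangle$

\section{Ending remarks}
We close by recording what is left of the weaker form of do Carmo's question.
Corollaries \ref{gauss} and \ref{circle} and Lemma \ref{bound} together give the
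following description of a hypothetical counterexample.

\begin{Proposition}
Let $M$ be a complete surface in $\R^3$ with non-zero constant mean curvature,
and suppose that the closure of its Gauss image contains no great circle. Then
$M$ has bounded curvature, its Gauss map has at least three gaps, every geodesic
ball of some fixed radius contains an umbilic, and
$$
\limsup_{r\rightarrow+\infty}\frac{\log\mathrm{Area}(B_r)}{r}>0 .
$$
\end{Proposition}

We do not know whether such a surface exists. Our method does not reach it,
because the mean value in the proof of Theorem \ref{plane} needs domains whose
boundary is negligible compared with their area. Such a surface cannot be
embedded, however. By a theorem of Meeks and Tinaglia, \cite{MT}, a connected
complete surface embedded in $\R^3$, with non-zero constant mean curvature and
bounded second fundamental form, has at most cubic area growth. Hence the closure
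of the Gauss image of every complete \emph{embedded} surface with non-zero
constant mean curvature contains a great circle.\par

When $M$ is invariant under a group of translations with compact quotient, it has
polynomial area growth if it is properly immersed, and its Gauss image is closed.
In that case Corollary \ref{circle} gives a great circle in the image itself.
Finally, the annuli of Theorem \ref{counter} are not embedded, since the closed
planar curve $\varphi(\cdot,0)$ has turning number two. Our examples thus leave
open the possibility that the original conjecture holds for embedded surfaces.

\end{document}
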